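\documentclass[12pt]{amsart}
\usepackage{times,fullpage}
\usepackage{latexsym,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{K\"ahler groups with vanishing fourth Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a K\"ahler group with vanishing fourth Betti number either has Kazhdan's property (T), or maps onto an infinite two-orbifold group with a finitely generated kernel that has relative property (T). In particular, a non-trivial K\"ahler group of cohomological dimension at most three is a closed orientable surface group as soon as it has the Haagerup property or is locally indicable.
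\end{abstract}

\maketitle

\section{Introduction}

Many theorems say that, within some class of low-dimensional groups, the only infinite K\"ahler groups are those coming from complex curves. For three-manifold groups this was proved by Kotschick~\cite{K3}, after Dimca and Suciu~\cite{DS} had settled the closed case; see also~\cite{K1}. There are analogous results for small cancellation groups~\cite{DG}, for groups of deficiency at least two~\cite{K2}, and for one-relator groups~\cite{BM2}. Behind them stands a single question, stated by Biswas and Mj~\cite[Question~1.1]{BM1}, who attribute closely related questions to Delzant and to Kotschick:
\emph{is every non-trivial K\"ahler group of cohomological dimension at most three the fundamental group of a closed orientable surface?}

The proof in~\cite{K3} first finds a finite covering with positive first Betti number. Its Albanese map is a fibration over a curve, and it remains to show that the kernel on fundamental groups is trivial. Both the first and the last step use three-manifold topology. The last one has no group-theoretic substitute, because the Rips construction~\cite{Rips} yields two-dimensional groups that map onto a surface group with infinite finitely generated kernel.

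In this paper both steps are carried out by K\"ahler geometry, with property (T) as the only obstruction. Recall that a pair $(\Gamma,K)$ of a group and a subgroup has \emph{relative property (T)} if every orthogonal representation of $\Gamma$ on a Hilbert space that has almost invariant vectors has a non-zero $K$-invariant vector. For $K=\Gamma$ this is Kazhdan's property (T). In place of a dimension bound we only need the vanishing of one Betti number.

\begin{thm}\label{t:main}
Let $\Gamma$ be a K\"ahler group with $H_4(\Gamma;\R)=0$. Then there is an exact sequence
$$
1\longrightarrow K\longrightarrow\Gamma\longrightarrow Q\longrightarrow 1
$$
with the following properties:
\begin{enumerate}
\item[(i)] $Q$ is trivial, or is the fundamental group of a closed orientable two-orbifold of non-positive Euler characteristic;
\item[(ii)] the pair $(\Gamma,K)$ has relative property (T);
\item[(iii)] $K$ is finitely generated, and no subgroup of finite index in $K$ maps onto $\Z$.
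\end{enumerate}
\end{thm}

This answers the question for two large classes of groups.

\begin{cor}\label{c:main}
Let $\Gamma$ be an infinite K\"ahler group with $H_4(\Gamma;\R)=0$, for instance one of cohomological dimension at most three. Assume that
\begin{enumerate}
\item[(a)] $\Gamma$ has the Haagerup property, or that
\item[(b)] every infinite finitely generated subgroup of $\Gamma$ virtually maps onto $\Z$.
\end{enumerate}
Then $\Gamma$ maps onto the fundamental group of a closed orientable two-orbifold with finite kernel. If $\Gamma$ is torsion-free, it is a closed orientable surface group.
\end{cor}

Condition (a) holds for all amenable groups, and for groups acting properly on CAT(0) cube complexes or on real or complex hyperbolic spaces, cf.~\cite{CCJJV}. Condition (b) holds for locally indicable groups, and, by Agol's theorem~\cite{Agol}, for three-manifold groups. So the result of~\cite{K3} is a special case. For cubulated groups there is earlier work, without a dimension bound, by Delzant and Py~\cite{DP2}. The proof also gives a statement about complex surfaces.

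\begin{cor}\label{c:surf}
Let $X$ be a compact K\"ahler surface whose fundamental group $\Gamma$ has the Haagerup property. Unless $\Gamma$ is finite or virtually a surface group, the image of $[X]$ in $H_4(\Gamma;\R)$ is non-zero.
\end{cor}

The closest precursor of Theorem~\ref{t:main} is Reznikov's theorem~\cite{Rez} that a K\"ahler group with vanishing second Betti number has property (T). The question above is easy for manifolds with a K\"ahler class that vanishes on $\pi_2$, compare~\cite{DDJ}. The preprint~\cite{BM1} states a positive answer in dimension two for projective manifolds with holomorphically convex universal covering. We could not verify the proof of its Theorem~4.7, which identifies $\Hom(A,\Z\Gamma)$ with $\Hom(A,\Z)\otimes\Z\Gamma$ for a free abelian group $A$ of possibly infinite rank, and we do not use it. We do not settle the question in full either: the case of an infinite $K$ in Theorem~\ref{t:main} remains open.

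The fibration is constructed by combining known techniques. The main new ingredient is Theorem~\ref{t:rel} below, which controls its kernel. There we show that, for a suitable eigenvalue problem, all sections of low frequency of a flat Hilbert bundle are exactly parallel along some fibers.

\section{The proof}

Let $(X,\omega)$ be a closed K\"ahler manifold with fundamental group $\Gamma$, universal covering $\tilde X$ and classifying map $c\colon X\longrightarrow B\Gamma$. After multiplying by $\C P^1$ if necessary, its complex dimension $n$ is at least $2$. Homology and cohomology have real coefficients unless others are shown. Instead of $H_4(\Gamma)=0$ we only assume
\begin{equation}\label{eq:hyp}
c_*\big([X]\cap\omega^{n-2}\big)=0\in H_4(\Gamma)\ .
\end{equation}
If $\Gamma$ has property (T), then Theorem~\ref{t:main} holds with $K=\Gamma$. So we assume that it does not.

\subsection{Finite coverings and the rank of holomorphic maps}

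The transfer to a finite covering $X'$ commutes with classifying maps and sends $[X]\cap\omega^{n-2}$ to $[X']\cap\omega^{n-2}$. Hence all finite coverings of $X$ satisfy~\eqref{eq:hyp}.

\begin{lem}\label{l:rank}
Let $\Gamma$ act by holomorphic isometries on a complex Hilbert space or a polydisc $Y$. Then every equivariant holomorphic map $\tilde X\longrightarrow Y$ has complex rank at most one.
\end{lem}
\begin{proof}
The pullback of the K\"ahler form of $Y$ descends to a closed semipositive $(1,1)$-form $\alpha$ on $X$. It is exact on $\tilde X$, so its class comes from $H^2(\Gamma)$. By~\eqref{eq:hyp} the non-negative form $\alpha^2\wedge\omega^{n-2}$ has integral zero. It therefore vanishes, and $\alpha$ has rank at most one.
\end{proof}

\subsection{Flat Hilbert bundles}\label{ss:flat}

Let $V$ be an orthogonal representation of $\Gamma$ on a real Hilbert space. Sections of the associated flat bundle on $X$ are equivariant maps $u\colon\tilde X\longrightarrow V$. Poincar\'e inequalities and local estimates for scalar elliptic operators hold for $V$-valued functions with the usual constants, as one sees by summing over an orthonormal basis.

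Put $d^c=\frac{i}{2}(\bar\partial-\partial)$ and $dv=\omega^n/n!$. In a coframe with $\omega=i\sum\eta_j\wedge\bar\eta_j$ we write
$$
h=dd^cu=i\sum h_{jk}\,\eta_j\wedge\bar\eta_k\ ,\qquad \tr h=\sum h_{jj}\ ,\qquad |h|^2=\sum|h_{jk}|^2\ .
$$
Then $\langle h\wedge h\rangle\wedge\omega^{n-2}/(n-2)!=(|\tr h|^2-|h|^2)\,dv$. Since $\langle h\wedge h\rangle=d\langle d^cu\wedge h\rangle$, we obtain the flat case of the Siu--Sampson identity:
\begin{equation}\label{eq:SS}
\int_X|h|^2\,dv=\int_X|\tr h|^2\,dv\ .
\end{equation}
The same computation applies if $u$ is equivariant for an affine action with linear part $V$.

\subsection{Positivity of the first Betti number}

The next proposition is in the tradition of the factorization theorems of~\cite{CT,DP1}. The end of its proof is the argument of Corlette and Simpson~\cite{CS} for representations of rank two.

\begin{prop}\label{p:b1}
Some finite covering of $X$ has positive first Betti number.
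\end{prop}
\begin{proof}
Suppose not. Then every virtually solvable quotient of $\Gamma$ is finite.

Since $\Gamma$ does not have property (T), a theorem of Korevaar--Schoen~\cite{KS} and Mok~\cite{Mok} provides an affine isometric action on a real Hilbert space $V$, together with a non-constant equivariant harmonic map $u\colon\tilde X\longrightarrow V$. By~\eqref{eq:SS} we have $dd^cu=0$. Thus $\partial u$ is a closed holomorphic one-form. Its primitive $\Phi\colon\tilde X\longrightarrow V\otimes\C$ is equivariant for an affine unitary action, and has generic rank one by Lemma~\ref{l:rank}.

We claim that $\Phi$ factors equivariantly through a Riemann surface. Fix $x\in\tilde X$. Near $(x,x)$, the analytic set $\{\Phi(y)=\Phi(y')\}$ is defined by finitely many coordinates of $\Phi$. So there are a neighborhood $U$ of $x$ and a linear map $p\colon V\otimes\C\longrightarrow\C^m$ that is injective on $\Phi(U)$. All fibers of $p\circ\Phi$ on $U$ have pure codimension one. By Remmert's rank theorem its image is an analytic curve, after shrinking $U$. Lifting to the normalization and shrinking again, we get $\Phi|_U=\Psi\circ g$, where $g$ is a non-constant holomorphic function and $\Psi$ is injective and holomorphic on the open set $g(U)\subset\C$.

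Given two such maps $\Psi$ and $\Psi'$, the set $\{\Psi(z)=\Psi'(z')\}$ is analytic, and both of its projections are injective. Its non-isolated points therefore form a closed set, which is the graph of a biholomorphism between open sets. These are the points at which $\Psi$ and $\Psi'$ have the same image germ. Gluing the sets $g(U)$ along these graphs gives a connected Hausdorff Riemann surface $\Sigma$, whose points are the image germs of $\Phi$. The group $\Gamma$ acts on $\Sigma$, and $\Phi$ factors through an equivariant holomorphic map $\tilde X\longrightarrow\Sigma$, as claimed.

Since $\Sigma$ carries non-constant holomorphic functions, its universal covering $\tilde\Sigma$ is $\C$ or the disc $\D$. The lift $\tilde X\longrightarrow\tilde\Sigma$ is equivariant for a homomorphism $\rho\colon\Gamma\longrightarrow\operatorname{Aut}(\tilde\Sigma)$. The image of $\rho$ is infinite by the maximum principle, hence not virtually solvable. Therefore $\tilde\Sigma=\D$. By Selberg's lemma we may pass to a finite covering and assume that $\rho$ lifts to $SU(1,1)\subset SL_2(\C)$, with torsion-free Zariski dense image.

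Gromov and Schoen proved that a K\"ahler group which is an amalgam over a subgroup of indices at least $2$ and $3$ maps onto a cocompact Fuchsian group; see~\cite{GS} and~\cite[Chapter~6]{ABCKT}. An amalgam with both indices equal to $2$ maps onto the infinite dihedral group. So our $\Gamma$ is not a non-trivial amalgam, and, as $b_1(\Gamma)=0$, it has Serre's property FA. By~\cite[I.6.2]{Serre}, all traces of all its representations in $SL_2(\C)$ are algebraic integers. Hence the character variety is finite, every irreducible representation in $SL_2(\C)$ is rigid, and $\rho$ is conjugate to a representation over a number field $k$.

Consider the conjugates $\rho^\tau$ under the embeddings $\tau\colon k\longrightarrow\C$. Their product has discrete image. Indeed, if $\rho(\gamma_1),\ldots,\rho(\gamma_4)$ is a basis of the matrix algebra, then $\rho(\gamma)$ is determined by the traces of the $\rho(\gamma\gamma_i)$, which are integers of $k$. By Simpson~\cite[Lemma~4.5]{Sim}, a rigid Zariski dense representation of a K\"ahler group underlies a complex variation of Hodge structure. In rank two this means that $\rho^\tau$ is either unitary, or is conjugate into $SU(1,1)$ and admits a non-constant equivariant holomorphic map to $\D$.

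Discarding the unitary factors, we obtain an infinite discrete torsion-free group $\Lambda\subset SU(1,1)^N$ and a non-constant holomorphic map $X\longrightarrow\D^N/\Lambda$. By Lemma~\ref{l:rank} its image is a compact curve. The normalization of this curve has genus at least two, and $X$ maps onto it. Thus $b_1(X)>0$, a contradiction.
\end{proof}

\subsection{The fibration}

Let $X'\longrightarrow X$ be a finite Galois covering with group $G$ and $b_1(X')>0$. By Lemma~\ref{l:rank} its Albanese image is a curve $S'$. Such an image is smooth, of positive genus, and the Albanese map has connected fibers. The group $G$ acts on $S'$, and we get a holomorphic map $f\colon X\longrightarrow S=S'/G$ with connected fibers.

Let $F$ be a smooth fiber, and let $K$ be the image of $\pi_1(F)$ in $\Gamma$. Then $K$ is finitely generated and normal, and $Q=\Gamma/K$ is the orbifold fundamental group of $S$, with the multiplicities of the fibers as orbifold orders; see~\cite{Cat}. The image of the fundamental group of a general fiber of $X'\longrightarrow S'$ has finite index in $K$ and infinite index in $\Gamma$. So $Q$ is infinite, which gives (i).

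We now pass to the covering defined by a torsion-free subgroup of finite index in $Q$. This does not change $K$, and it suffices to prove (ii) and (iii) for the covering. We may thus assume that $f$ is a \emph{good fibration}, by which we mean that $S$ has positive genus, the fibers are connected, and
$$
1\longrightarrow K\longrightarrow\Gamma\stackrel{f_*}{\longrightarrow}\pi_1(S)\longrightarrow 1
$$
is exact, where $K$ is the image of $\pi_1(F)$. The smooth fibers of the lift $\tilde X\longrightarrow\tilde S$ are then copies of the connected covering $\hat F\longrightarrow F$ with group $K$.

\begin{lem}\label{l:fiber}
The class $z=[F]\cap\omega^{n-2}\in H_2(F)$ maps to zero in $H_2(K)$.
\end{lem}
\begin{proof}
Let $Q=\pi_1(S)$, and let $\epsilon$ be the generator of $H^2(S;\R Q)=H^2_c(\tilde S)$. In $H^2(X;\R Q)=H^2_c(\tilde X/K)$ the class $f^*\epsilon$ is Poincar\'e dual to a fiber. Hence $([X]\cap\omega^{n-2})\cap f^*\epsilon$ is the image of $z$ in $H_2(X;\R Q)=H_2(\tilde X/K)$. Since $S$ is aspherical, $f^*\epsilon$ is pulled back from $B\Gamma$. By~\eqref{eq:hyp} and the naturality of the cap product, $z$ vanishes in $H_2(\Gamma;\R Q)=H_2(K)$.
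\end{proof}

Statement (ii) is now a consequence of the following result, in which~\eqref{eq:hyp} is not assumed.

\begin{thm}\label{t:rel}
Let $f\colon X\longrightarrow S$ be a good fibration of a closed K\"ahler manifold of dimension $n\geq 2$. If $[F]\cap\omega^{n-2}$ maps to zero in $H_2(K;\R)$, then $(\pi_1(X),K)$ has relative property (T).
\end{thm}

The proof takes up the next two subsections.

\subsection{The energy along the fibers}

Choose concentric closed discs $D\subset D'$ of different radii in a chart of $S$, consisting of regular values of $f$. Symplectic parallel transport along the radii gives a trivialization $f^{-1}(D')=D'\times F$ in which the restriction $\zeta$ of $\omega^{n-2}/(n-2)!$ to $F_s=f^{-1}(s)$ is independent of $s$. We fix a lift $D'\times\hat F\subset\tilde X$.

Let $u$ be a smooth section of a flat bundle as in~\ref{ss:flat}, and let $h=dd^cu$. The energy of $u$ on $F_s$ is
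$$
e(s)=\int_{F_s}\langle du\wedge d^cu\rangle\wedge\zeta=\frac12\int_{F_s}\big|d(u|_{F_s})\big|^2\ .
$$
Over $D$ we use coframes in which $\eta_1$ vanishes on the fibers. Put
$$
h'=h-i\,h_{11}\,\eta_1\wedge\bar\eta_1\quad\text{on }f^{-1}(D)\ ,\qquad h'=h\quad\text{elsewhere,}
$$
and
$$
N(u)=\int_X|h'|^2\,dv=\int_X|h|^2\,dv-\int_{f^{-1}(D)}|h_{11}|^2\,dv\ .
$$
The letter $C$ denotes positive constants that do not depend on $V$, $u$ or $s$.

\begin{prop}\label{p:est}
Under the assumptions of Theorem~\ref{t:rel} we have $\int_De(s)\,ds\leq C\,N(u)$.
\end{prop}
\begin{proof}
\emph{Step 1: the homological assumption in terms of forms.}
Choose a compactly supported smooth function $\chi$ on $\hat F$ whose $K$-translates sum to $1$, and put $\hat\zeta=\chi\zeta$. We claim that
\begin{equation}\label{eq:hopf}
d\hat\zeta=\sum_{j=1}^r(k_j^*\psi_j-\psi_j)
\end{equation}
for some $k_j\in K$ and some closed compactly supported $(2n-3)$-forms $\psi_j$ on $\hat F$.

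Let $A_i$ be the space of compactly supported forms of degree $2n-2-i$ on $\hat F$. Using $\chi$ one splits the surjection $\R K\otimes_\R A_i\longrightarrow A_i$, so $A_i$ is a projective $\R K$-module. By Poincar\'e duality the complex $A_*$ computes $H_*(\hat F)$, and its coinvariants, which are the forms on $F$, compute $H_*(F)$. As $\hat F$ is connected, $A_1\longrightarrow A_0\longrightarrow\R$ is the beginning of a projective resolution. If $Z_1\subset A_1$ denotes the closed forms, then
$$
H_2(K)=\ker\big((Z_1)_K\longrightarrow(A_1)_K\big)\ ,
$$
and the image of $[F]\cap\zeta$ in $H_2(K)$ is represented by $d\hat\zeta$. Its vanishing in $(Z_1)_K$ is~\eqref{eq:hopf}.

\emph{Step 2: a single fiber.}
For $s\in D'$ define the periods
$$
P_j(s)=\int_{\{s\}\times\hat F}d^cu\wedge\psi_j\ \in V\ .
$$
For any constant $a\in V$, Stokes's theorem on $\{s\}\times\hat F$ gives
$$
e(s)=\int\langle d(u-a)\wedge d^cu\rangle\wedge\hat\zeta
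=-\int\langle u-a,h\rangle\wedge\hat\zeta+\int\langle u-a,d^cu\rangle\wedge d\hat\zeta\ .
$$
Now insert~\eqref{eq:hopf}. The one-form $\langle u,d^cu\rangle$ is $K$-invariant and so contributes nothing, while $\int d^cu\wedge k_j^*\psi_j=k_j^{-1}P_j(s)$. Therefore
\begin{equation}\label{eq:e}
e(s)=-\int\langle u-a,h\rangle\wedge\hat\zeta-\sum_j\langle k_ja-a,P_j(s)\rangle\ .
\end{equation}
Let $\Omega\subset\hat F$ be a compact connected smooth domain containing the support of $\hat\zeta$, a ball $B$, and the balls $k_jB$. Let $a$ be the mean value of $u$ on $\{s\}\times\Omega$. The Poincar\'e inequality gives $\|u-a\|_{L^2(\Omega)}\leq C\sqrt{e(s)}$. For $x\in B$ we have $|k_ja-a|\leq|a-u(x)|+|u(k_jx)-a|$, so also $|k_ja-a|\leq C\sqrt{e(s)}$. Since $h$ and $h'$ have the same restriction to $F_s$, equation~\eqref{eq:e} yields
\begin{equation}\label{eq:single}
e(s)\leq C\Big(\int_{F_s}|h'|^2+\sum_j|P_j(s)|^2\Big)\ .
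\end{equation}

\emph{Step 3: the periods.}
Fix $j$, and drop it from the notation. Let $\xi$ be a coordinate vector field on $D'$, lifted to the product $D'\times\hat F$. As $\psi$ is closed, Cartan's formula gives
$$
\xi P=\int_{\{s\}\times\hat F}(\iota_\xi h)\wedge\psi\ .
$$
The form $\iota_\xi(\eta_1\wedge\bar\eta_1)$ vanishes on the fibers, so we can replace $h$ by $h'$ here. Hence
\begin{equation}\label{eq:dP}
\int_{D'}|dP|^2\leq C\,N(u)\ .
\end{equation}

It remains to bound an average of $P$. Let $W\subset\tilde S$ and $U\subset\tilde X$ be the complements of the full preimages of $D$. We claim that $H_1(U)\longrightarrow H_1(W)$ is injective. By excision and the connectedness of $\hat F$, the map $H_2(\tilde X,U)\longrightarrow H_2(\tilde S,W)$ is an isomorphism. The boundary map $H_2(\tilde S,W)\longrightarrow H_1(W)$ is an isomorphism because $\tilde S$ is contractible. The boundary map $H_2(\tilde X,U)\longrightarrow H_1(U)$ is onto because $\tilde X$ is simply connected. This proves the claim. In particular, every one-cycle in a fiber contained in $U$ bounds in $U$.

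Let $\tau$ be a two-form of integral one, supported in a small disc in the interior of $D'\setminus D$. Then $\psi\wedge\tau$ is a closed compactly supported form on $U$, Poincar\'e dual to a one-cycle in a fiber. So $\psi\wedge\tau=d\Xi$ for a form $\Xi$ with compact support in $U$, which does not depend on $u$. Since $h=h'$ on $U$, we find
$$
\Big|\int_{D'}P\,\tau\Big|=\Big|\int_Ud^cu\wedge d\Xi\Big|=\Big|\int_Uh\wedge\Xi\Big|\leq C\sqrt{N(u)}\ .
$$
Together with~\eqref{eq:dP} and the Poincar\'e inequality on $D'$, this gives $\int_{D'}|P|^2\leq C\,N(u)$. Integrating~\eqref{eq:single} over $D$ completes the proof.
\end{proof}

\subsection{The main argument}

We now construct a resolvent operator that contracts the energy along the fibers. The scheme is borrowed from the gradient estimates of Bakry and \'Emery~\cite{BE}. The positivity behind it is related to Toledo's theorem~\cite{Tol} on the plurisubharmonicity of the energy on Teichm\"uller space.

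Let $\sigma\geq 0$ be a non-zero smooth two-form on $S$ with support in $D$. Then $f^*\sigma=b\cdot i\eta_1\wedge\bar\eta_1$, where $b\geq 0$ is a smooth function on $X$ supported in $f^{-1}(D)$. For sections $u$ and $w$ put
$$
E(w,u)=\int_X\langle dw\wedge d^cu\rangle\wedge\frac{\omega^{n-1}}{(n-1)!}\ ,\qquad
E_f(w,u)=\int_X\langle dw\wedge d^cu\rangle\wedge f^*\sigma\wedge\frac{\omega^{n-2}}{(n-2)!}\ .
$$
These forms are symmetric and positive semidefinite. We have $E(u,u)=\frac12\int_X|du|^2\,dv$ and $E_f(u,u)=\int_De\,\sigma$. With $h=dd^cu$, Stokes's theorem gives
\begin{equation}\label{eq:parts}
E(w,u)=-\int_X\langle w,\tr h\rangle\,dv\ ,\qquad
E_f(w,u)=-\int_{f^{-1}(D)}b\,\langle w,\tr h-h_{11}\rangle\,dv\ .
\end{equation}

Let $\mathcal H$ be the Sobolev space of sections with one derivative in $L^2$, equipped with the scalar product
$$
(w,u)=E(w,u)+\int_Xb\,\langle w,u\rangle\,dv\ .
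$$
Its norm is equivalent to the usual one, by the Poincar\'e inequality for the function $|u|$. Define an operator $R$ on $\mathcal H$ by
$$
(Rw,u)=\int_Xb\,\langle w,u\rangle\,dv\qquad\text{for all }u\in\mathcal H\ .
$$
It is self-adjoint, and $0\leq R\leq 1$.

\begin{lem}\label{l:contr}
There is a $q<1$ such that $E_f(Rw,Rw)\leq q^2\,E_f(w,w)$ for all $w\in\mathcal H$.
\end{lem}
\begin{proof}
By density we may take $w$ to be smooth. By~\eqref{eq:parts}, the section $u=Rw$ is a weak solution of the elliptic equation
\begin{equation}\label{eq:ell}
\tr h=b\,(u-w)\ ,\qquad h=dd^cu\ .
\end{equation}
So $u$ is smooth, and $\tr h$ vanishes outside $f^{-1}(D)$, in particular near all singular fibers. Using~\eqref{eq:parts}, \eqref{eq:ell} and finally~\eqref{eq:SS}, we compute
\begin{align*}
2E_f(w-u,u)&=2\int_{f^{-1}(D)}\langle\tr h,\tr h-h_{11}\rangle\,dv\\
&=\int_{f^{-1}(D)}\big(|\tr h|^2-|h_{11}|^2+|\tr h-h_{11}|^2\big)\,dv\\
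&\geq\int_X|\tr h|^2\,dv-\int_{f^{-1}(D)}|h_{11}|^2\,dv\ =\ N(u)\ .
\end{align*}
By Proposition~\ref{p:est} there is a $\delta>0$, independent of $u$, with $N(u)\geq 2\delta E_f(u,u)$. Thus $(1+\delta)E_f(u,u)\leq E_f(w,u)$. The Cauchy--Schwarz inequality gives the lemma with $q=1/(1+\delta)$.
\end{proof}

To prove Theorem~\ref{t:rel}, suppose that $V$ has almost invariant vectors. Let $\phi\geq 0$ be a compactly supported smooth function on $\tilde X$ whose $\Gamma$-translates sum to $1$. A unit vector $a\in V$ defines the section $w(x)=\sum_\gamma\phi(\gamma^{-1}x)\,\gamma a$. As $a$ becomes more and more invariant, $|w|\to 1$ and $|dw|\to 0$ uniformly. Hence $(Rw,w)/(w,w)\to 1$, and $1$ lies in the spectrum of $R$.

Choose $q'$ with $q<q'<1$, and let $u\neq 0$ lie in the spectral subspace of $R$ for the interval $[q',1]$. For every $m$ we can write $u=R^mw_m$ with $\|w_m\|\leq(q')^{-m}\|u\|$. In particular $u$ is smooth, by~\eqref{eq:ell}. Since $E_f$ is a bounded form on $\mathcal H$, Lemma~\ref{l:contr} gives
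$$
E_f(u,u)\leq q^{2m}E_f(w_m,w_m)\leq C\,(q/q')^{2m}\|u\|^2\ .
$$
Letting $m\to\infty$ we conclude that $E_f(u,u)=0$.

On the other hand, $\int_Xb\,|u|^2\,dv=(Ru,u)>0$. So there is a point $s$ with $\sigma(s)>0$ such that $u$ does not vanish identically on $F_s$. As $e(s)=0$, the map $u$ is constant on the connected manifold $\{s\}\times\hat F$. Its value there is a non-zero $K$-invariant vector. This proves Theorem~\ref{t:rel}, and with it statement (ii).

\subsection{The abelianization of the kernel}

Statement (iii) follows from classical Hodge theory; compare Arapura~\cite{Ara} for closely related arguments. We first show that $L=H^1(K)$ vanishes.

The space $L$ is a monodromy-invariant subspace of $H^1(F)$. By Lemma~\ref{l:fiber} it is isotropic for the polarization $\int_Fx\wedge y\wedge\omega^{n-2}$. Let $\mathbb H$ be the variation of Hodge structure with fibers $H^1(F_s;\C)$ over the regular values of $f$. By Deligne~\cite[Proposition~1.13]{Del}, the local system $\mathbb H$ is semisimple. Moreover, each irreducible summand $M$ carries a polarized complex variation of Hodge structure, and $\Hom(M,\mathbb H)$ carries a Hodge structure, such that $M\otimes\Hom(M,\mathbb H)$ embeds in $\mathbb H$ as a subvariation.

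Take $M\subset L\otimes\C$. As $\mathbb H$ has only two Hodge types, one of the two tensor factors has a single type. If this were $\Hom(M,\mathbb H)$, then $M$ itself would be a subvariation. So $L\otimes\C$ would contain a non-zero class of pure type, along with its conjugate, which is impossible in an isotropic subspace. Hence $M$ has a single type, and is unitary. The monodromy on $L$ is therefore unitary. Since it preserves the lattice $H^1(K;\Z)$, it is finite, and after passing to a covering of $S$ it is trivial.

Because $X$ is K\"ahler, $f^*$ is injective on $H^2(S)$. The five-term exact sequence then shows that $H^1(X)\longrightarrow H^1(K)$ is onto. But the Albanese map of $X$ has rank one by Lemma~\ref{l:rank}, and $f$ factors through it. So it is constant on $F$, and $H^1(X)$ restricts to zero on $F$. Thus $H^1(K)=0$.

Finally, every subgroup of finite index in $K$ contains a characteristic one, $K_1$ say, and it is enough to treat $K_1$. The group $\Gamma/K_1$ is an extension of $\pi_1(S)$ by a finite group. Such an extension splits over a subgroup of finite index: one first passes to the centralizer of the finite group, and then kills the class of the resulting central extension by a covering of suitable degree. So $K_1=\Gamma_1\cap K$ for a subgroup $\Gamma_1$ of finite index in $\Gamma$. The covering $\tilde X/\Gamma_1$ satisfies~\eqref{eq:hyp} and has a good fibration over $\tilde S/f_*\Gamma_1$ with kernel $K_1$. Hence $H^1(K_1)=0$, and Theorem~\ref{t:main} is proved.

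\subsection{The corollaries, and the remaining case}

A group with the Haagerup property has a representation with almost invariant vectors whose matrix coefficients vanish at infinity. No infinite subgroup fixes a non-zero vector in it. So under assumption (a) of Corollary~\ref{c:main} the group $K$ is finite by (ii), and under assumption (b) it is finite by (iii). As $\Gamma$ is infinite, $Q$ is non-trivial. If $\Gamma$ is torsion-free, then $\Gamma=Q$ and the orbifold has no cone points. This proves Corollary~\ref{c:main}.

For $n=2$, assumption~\eqref{eq:hyp} says that $[X]$ maps to zero in $H_4(\Gamma)$. Since this is all we used, Corollary~\ref{c:surf} follows in the same way.

By Theorem~\ref{t:main}, a counterexample to the question in the introduction would be either an infinite Kazhdan group, or an extension of a two-orbifold group by an infinite subgroup with relative property (T). Two-dimensional groups of both kinds exist; for the second kind see~\cite{OW}. The arguments given here do not decide whether such a group can be K\"ahler.

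\end{document}
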